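# Rigorous Renormalization Group Flow of the d=1 XXZ Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-size critical exponents of the spin-½ XXZ chain follow the Kosterlitz–Thouless renormalization group (RG) equations, including their two-loop term. The error bound is uniform in the anisotropy on both sides of the transition. On the ordered side we also prove that the exponents have a scaling limit at a fixed ratio of chain length to correlation length. Along this limit the staggered exponent passes from 3/2 to 2. The main tool is a sum rule that expresses the finite-size energy through the scattering phase between the two edges of the Fermi sea. The flow was predicted by field theory, and our contribution is its proof.

## 1 Introduction

Critical exponents belong to infinite systems, but they are estimated on finite ones. Near a Kosterlitz–Thouless (KT) transition three difficulties stand in the way of controlling the difference.

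The first is the marginal operator. Novotny and Evertz [1] combined a loop algorithm with a Monte Carlo RG to estimate the exponent $y_{0,1}$ of the XXZ chain, which governs the staggered $S^z$ correlations. Their estimates in the massless phase were still drifting at the last iteration. They left open the comparison with the KT equations [2], as well as the exponents of the operators $O_{1,0}$ and $O_{2,0}$. The finite-size flow has been derived by conformal perturbation theory and Bethe-Ansatz asymptotics [3–6], most completely by Lukyanov [6], and it underlies level spectroscopy [7]. These derivations are not proofs.

The second difficulty is the mathematical control of the model. Following Yang and Yang [8], the condensation of the Bethe roots was established in Refs. [9,10], and the correlation length of the ordered phase in Ref. [11]. The six-vertex height function is now known to converge to the Gaussian free field [12,13]. These results concern a fixed anisotropy and do not describe the flow.

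The third difficulty is uniformity through the transition, where the Bethe roots move from a line to a circle. The scaling limit on the ordered side has been studied without proofs [14,15]. Rigorous results for other models include the KT line of the dilute Coulomb gas [16] and the essential singularity of the planar XY model [17]. We know of no proof of the flow of a finite-size spectrum through a KT transition.

In this paper we give such a proof for
$$
{\cal H}=\sum_{i=1}^N\left(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1}+\lambda\,\sigma^z_i\sigma^z_{i+1}\right),\tag{1}
$$
with $N$ even and periodic boundary conditions. Write $\lambda=\cos\gamma$, where $0\le\gamma\le\pi/2$ for $0\le\lambda\le1$ and $\gamma=i\eta$ for $\lambda>1$. Put $v_F=2\pi\sin\gamma/\gamma$. Let $\xi=e^{\pi^2/2\eta}$ for $\lambda>1$, and $\xi=\infty$ otherwise.

We follow two kinds of levels.

- $E_{S,0}$ is the lowest energy with total $S^z=S$. It is simple by the Perron–Frobenius theorem, and therefore analytic in $\lambda$.
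- $E_{0,1}$ is the Néel level. At $\lambda=1$ the level $E_{1,0}$ belongs to a triplet [18]. Consider the $S^z=0$ states whose spin-reversal parity is opposite to that of the ground state. They have odd total spin, so the $S^z=0$ member of this triplet is the simple lowest level among them. We define $E_{0,1}$ as its analytic continuation in $\lambda$, which exists by Rellich's theorem.

The finite-size exponents are
$$
x_{i,j}(N)=\frac{N\,(E_{i,j}-E_{0,0})}{2\pi v_F},\qquad y_{i,j}(N)=2-x_{i,j}(N).\tag{2}
$$
Our main result, Theorem 3, determines them uniformly near $\lambda=1$, up to the square of the running coupling.

Throughout, $S$ is fixed and $N$ is large. Constants $C,c>0$ depend only on $S$, except that for $0<\lambda<\frac12$ they may also depend on $\lambda$.

## 2 Bethe-Ansatz Method

### 2.1 The equations

Let $U=\infty$ for $\lambda\le1$ and $U=\pi/2\eta$ for $\lambda>1$, so that $\xi=e^{\pi U}$. Rapidities lie in $J=(-U,U)$. For $\lambda>1$, convolutions are taken on the circle of length $2U$. Define
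$$
K_{\beta,\phi}(u)=\frac{\beta}{\pi}\,\frac{\sin\phi}{\cosh2\beta u-\cos\phi},\qquad 
\hat K_{\beta,\phi}(k)=\frac{\sinh[(\pi-\phi)k/2\beta]}{\sinh[\pi k/2\beta]},\tag{3}
$$
where the Fourier transform holds for $\beta>0$ and $0<\phi<\pi$.

Set $a_m=K_{\gamma,m\gamma}$ and $\theta_m(u)=\int_0^ua_m$. At $\lambda=1$, $a_m$ is the Lorentzian with transform $e^{-m|k|/2}$. For $\lambda>1$ it is the periodization of that Lorentzian. We abbreviate $a=a_2$ and $\theta=\theta_2$, and introduce a function $s$ on $J$:
$$
\theta(u)=\tfrac12-\tfrac1\pi\arctan(\tan\gamma\coth\gamma u)\quad(0<u<2U),\qquad 
s(u)=\tfrac1\pi\arctan(\tan\gamma\tanh\gamma u).\tag{4}
$$
All these functions are even in $\gamma$ and analytic in $\lambda$ through $\lambda=1$.

A state is labelled by $(S,\epsilon)$. We take $\epsilon=0$ for $E_{S,0}$, and $(S,\epsilon)=(1,1)$, with $\lambda>0$, for $E_{0,1}$. It has $M=N/2-S$ real roots $u_1<\dots<u_M=\Lambda$, symmetric about zero, which solve
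$$
z(u_j)=j-\tfrac{M+1}2,\qquad z(u)=N\theta_1(u)-\sum_k\theta(u-u_k)+\epsilon s(u).\tag{5}
$$
The momenta are $p_j=\pi-2\pi\theta_1(u_j)$. For $\epsilon=1$ there is one more momentum, $p_0=0$. Its scattering phase is $2\pi s$, and its own Bethe equation holds by symmetry. The Bethe wave function [8]
$$
\sum_P{\rm sgn}(P)\prod_{j<k}\left(1+e^{i(p_{Pj}+p_{Pk})}-2\lambda e^{ip_{Pj}}\right)\prod_je^{ip_{Pj}x_j}
$$
is then either zero or an eigenvector, with energy
$$
E=N\lambda-2v_F\sum_ja_1(u_j)+4\epsilon(1-\lambda).\tag{6}
$$

### 2.2 Control of the roots

Let $\rho_0(u)=1/(2\cosh\pi u)$. Let $\rho=\rho_0$ for $\lambda\le1$, and let $\rho$ be its periodization for $\lambda>1$. Then $\rho+a*\rho=a_1$. The inverse of $1+a*$ is $1-R*$, where [8,9]
$$
R=K_{\alpha,\alpha}*\rho,\qquad \alpha=\frac{\pi\gamma}{\pi-\gamma}\quad(\lambda\le1),\qquad\alpha=\gamma\quad(\lambda>1).\tag{7}
$$
Both factors are even, nonnegative and nonincreasing on $[0,U)$, so the same holds for $R$. On the line, $0\le\hat R\le(1+e^{|k|})^{-1}$ and $\|R'\|_1=2R(0)$. Periodization does not increase $L^1$ norms. In all cases, therefore,
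$$
\textstyle\int_JR\le\frac12,\qquad\|R'\|_1\le\frac{2\ln2}{\pi}<0.45 .
$$

Let $n(u)$ be the odd step function with a unit jump at each root. Step functions take their midpoint values at jumps. Put
$$
f=z-n,\qquad Z(u)=\int_0^u\rho,\qquad h=z-NZ,\qquad Y(u)=N\int_u^U\rho .
$$
Thus $f$ jumps from $\frac12$ to $-\frac12$ at each root. Its limit $f(U)$ equals $S(1-\gamma/\pi)+\epsilon\gamma/\pi$ for $\lambda\le1$, and $S-\epsilon/2$ for $\lambda>1$.

Now differentiate Eq. (5), substitute $dn=z'du-df$, and apply $1-R*$. For $\lambda\le1$ we have $s'=K_{\gamma,\pi-2\gamma}$. For $\lambda>1$ we have $s'=-a(\cdot-U)$, and the periodic extension of $f$ has an extra jump $-2f(U)$ at $U$. The result is
$$
h=\sigma+R*f,\qquad
\sigma'=\begin{cases}\epsilon K_{\alpha,\pi-\alpha}&\lambda\le1,\\ 2(S-\epsilon)R(\cdot-U)&\lambda>1,\end{cases}\tag{8}
$$
with $\sigma$ odd. In particular $\sigma'\ge0$, and $0\le\sigma\le S/2$ on $[0,U)$.

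**Lemma 1.** *Eq. (5) has a solution, analytic in $\lambda$, whose energy is $E_{S,0}$ or $E_{0,1}$ respectively. It satisfies:*

1. *$-\frac12\le f\le\max(\frac12,2S)$ on $[0,U)$;*
2. *$z'\ge N\rho/10\ge1/20$ on $[-\Lambda,\Lambda]$;*
3. *$\frac14\le Y(\Lambda)\le C$.*

*Proof.* We first show that any symmetric solution with $z'\ge0$ on $[-\Lambda,\Lambda]$ satisfies the three bounds. For such a solution $|f|\le\frac12$ on that interval. Let $f_\pm=\sup_{(0,U)}(\pm f)\ge\frac12$. For $u\ge0$,
$$
(R*f)(u)=\int_0^U[R(u-v)-R(u+v)]f(v)\,dv\in[-f_-/2,\;f_+/2],\tag{9}
$$
because the kernel is nonnegative and has mass at most $\frac12$. Also $Y=N/4-z+\sigma+R*f$, which for $u>\Lambda$ reads
$$
f=S/2-Y+\sigma+R*f.\tag{10}
$$
Hence $f_+\le\max(\frac12,S+f_+/2)$, which gives the upper bound in item 1.

Next, with $I=\int_u^\infty\rho_0\le\frac14$, we have $\rho_0(u)=\frac12\sin2\pi I\ge2I$. Since $\rho\ge\rho_0$ and $Y\le NI$, it follows that $N\rho\ge2Y$.

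Suppose that $f_->\frac12$. As $f(\Lambda+)=-\frac12$ and $f(U)\ge0$, the minimum of $f$ is attained at some $u\in(\Lambda,U)$, where $z'(u)=0$. There Eqs. (9) and (10) give $N\rho\ge2Y\ge S+f_-$. But then Eq. (8) gives
$$
z'\ge N\rho-0.45\max(f_-,2S)>0,
$$
a contradiction. This proves item 1.

On $[0,\Lambda]$ we have $z\le N/4-(S+1)/2$, so $N\rho\ge2Y\ge S+\frac12$. On the other hand $|R'*f|\le0.9(S+\frac12)$. This proves item 2. Item 3 is Eq. (10) at $\Lambda+$.

We now continue the solution in $\lambda$, as in Refs. [8,10]. The Jacobian of Eq. (5) is $z'(u_j)\delta_{jk}+a(u_j-u_k)$. It is positive definite, by item 2 and because $\hat a\ge0$. The solution therefore continues locally and analytically, remains symmetric, and keeps $z'>0$ on $[-\Lambda,\Lambda]$. Item 3 keeps the roots in a compact part of $J$, and the boundedness of $z'$ keeps them distinct. The continuation thus never stops.

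For $\epsilon=0$ we start at $\lambda=0$. There $a=0$, and the wave function is a nonzero multiple of the free-fermion ground state. Since $E_{S,0}$ is simple, $E=E_{S,0}$ near $\lambda=0$. By analyticity this holds for all $\lambda\ge0$.

For $\epsilon=1$ we start at $\lambda=1$, where $s=0$, from the solution $(1,0)$. The wave function of that solution is nonzero, because its squared norm is a nonzero multiple of the Jacobian determinant [19]. Adding $p_0=0$ applies the total spin-lowering operator to it, up to a nonzero factor. Near $\lambda=1$ the wave function therefore has a nonzero component in the parity sector of $E_{0,1}$. Simplicity and analyticity again give $E=E_{0,1}$. ∎

Item 3 and the exponential decay of $\rho_0$ give
$$
\Lambda=\tfrac1\pi\ln\min(N,\xi)+O(1),\qquad \frac1{N\rho(u)}\le Ce^{-\pi(\Lambda-|u|)}.\tag{11}
$$

**Lemma 2.** *Let $q=f$ or $q=f^2-\frac1{12}$. For any interval $I\subset[-\Lambda,\Lambda]$ of length at least one and any $C^1$ function $\psi$,*
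$$
\Big|\int_Iq\,\psi\,du\Big|\le C\int_I\frac{|\psi|+|\psi'|}{N\rho}\,du .
$$

*Proof.* On $I$ the function $f$ is a sawtooth in $z$, so $q=Q'(z)$ with $Q$ continuous and periodic. Hence
$$
\int q\psi=\big[Q\psi/z'\big]-\int Q\,(\psi/z')'.
$$
We have $z'\ge N\rho/10$, and $|z''|\le CN\rho$ by Eq. (8). Since $|\rho'|\le\pi\rho$, each boundary term is bounded by the integral over the adjacent unit interval. ∎

## 3 Sum-Rule Method

We eliminate the driving term $N\rho$ from the energy by means of the Bethe equations themselves. This is a real-variable version of the dilogarithm argument of Refs. [20,21]. Here the interaction between the two edges of the sea is retained, because it carries the flow.

Let $e_\infty=\lambda-2v_F\int_Ja_1\rho$ and $X=N(E-Ne_\infty)/2\pi v_F$. Each $x_{i,j}(N)$ is a difference of two values of $X$. Put $w=NZ-n$. Then
$$
f=w+h,\qquad h(u)=\int_J\theta(u-v)\,dw(v)+\epsilon s(u),\qquad w(U)=S/2.\tag{12}
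$$
Eq. (6) gives $\pi X/N=\int_Ja_1\,dw+2\epsilon(1-\lambda)/v_F$. Integration by parts gives
$$
-\int_J\rho'f=\int_Ja_1\,dw+\epsilon\int_J\rho s'-2\rho(U)f(U).
$$
Moreover $\int_J\rho s'=2(1-\lambda)/v_F+\rho(U)$. This follows from Eq. (3) on the line, where $\rho(U)=0$, and from $a*\rho=a_1-\rho$ on the circle. Therefore
$$
X=-\frac N\pi\int_J\rho'f\,du+\frac{2N}\pi(S-\epsilon)\rho(U).\tag{13}
$$
The midpoint value of $f$ vanishes at each root, and $f^2$ extends continuously across the roots. Consequently
$$
N\rho f\,du=f\,dw=\left[\tfrac12(f^2)'-fh'\right]du.\tag{14}
$$

Below, integrals against $dw$ run over $[0,U)$, with half weight for an atom at zero.

**Lemma 3.** *For $N\le\xi$, up to errors $O(1/N+N/\xi)$,*
$$
X=\frac{S^2}4-\frac1{12}+2\iint\theta(u+v)\,dw(u)\,dw(v)+2\epsilon\int s\,dw,\tag{15}
$$
$$
X=f(U)^2-\frac1{12}-2\int_0^Ufh'\,du.\tag{16}
$$

*Proof.* Let $\chi=\tanh\pi u$. Then $|\rho'+\pi\chi\rho|\le2\pi(\rho-\rho_0)$, so Eq. (13) gives $X=2N\int_0^U\chi\rho f+O(N/\xi)$.

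The functions $1-\chi$ and $\chi'$ are $O(e^{-2\pi u})$, while $h'$ and $h''$ are bounded. By Eq. (14), Lemma 2 and Eq. (11),
$$
2N\int_0^U(1-\chi)\rho f=-f(0+)^2+\int_0^U\chi'f^2+O(1/N)=-f(0+)^2+\tfrac1{12}+O(1/N).
$$
Within the stated error we thus have $X=2N\int_0^U\rho f+f(0+)^2-\frac1{12}$. The last form in Eq. (14) now gives Eq. (16).

For Eq. (15), use $f\,dw=w\,dw+h\,dw$ instead. We have $2\int_{(0,U)}w\,dw=S^2/4-f(0+)^2$. Since $dw$ is even,
$$
h(u)=\int[\theta(u-v)+\theta(u+v)]\,dw(v)+\epsilon s(u).
$$
The term $\theta(u-v)$ drops out of $\int h\,dw$ by antisymmetry. ∎

## 4 Predictions for the d=1 XXZ Model

For $0\le\lambda\le1$ the expected dimensions are [1,22]
$$
x_{i,j}=i^2x_p+\frac{j^2}{4x_p},\qquad x_p=\frac{\pi-\gamma}{2\pi},
$$
and the staggered correlation exponent is $\eta_z=2x_{0,1}$. For $\lambda>1$ one expects the discontinuity value $y_{0,1}=2$.

Near $\lambda=1$ the levels should depend on two running couplings. In Lukyanov's scheme [6], and up to the sign convention for $g_\perp$, these obey
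$$
\frac{dg_\parallel}{d\ln N}=-\frac{2g_\perp^2}{2-g_\parallel},\qquad\frac{dg_\perp}{d\ln N}=-\frac{2g_\parallel g_\perp}{2-g_\parallel}.\tag{17}
$$
The solution with invariant $g_\parallel^2-g_\perp^2=\mu^2$ is
$$
g_\parallel=\mu\coth\mu l,\qquad g_\perp=\frac{\mu}{\sinh\mu l},\qquad\mu=\frac{2\gamma}\pi,\tag{18}
$$
where $l+\frac12\ln g_\perp=\ln N+\text{const}$. The term $\frac12\ln g_\perp$ is the two-loop correction. At $\lambda=1$ both couplings equal $1/l$. For $\lambda>1$ the parameter $\mu=i\pi/\ln\xi$ is imaginary, and the couplings diverge at $l=\ln\xi$.

None of these predictions is assumed below.

## 5 RG results

### 5.1 The ordered phase

**Theorem 1.** *For all $\lambda>1$ and $N\ge C\xi$, we have $|y_{0,1}(N)-2|\le Ce^{-cN/\xi}$.*

*Proof.* Both states involved have $S=\epsilon$. Hence $\sigma=0$, and the last term of Eq. (13) vanishes. Since $N\rho\ge N/2\xi$ is large, $z'>0$ on all of $J$. As $f(U)\le\frac12$, the function $f$ is a sawtooth in $z$ everywhere:
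$$
f=\sum_{m\ge1}\pm\frac{\sin2\pi mz}{\pi m}.
$$
The function $z=NZ+R*f$ is analytic for $|{\rm Im}\,u|<\frac12$, and $e^{2\pi iz}$ is periodic. For real $u$ and $0\le t\le\frac14$ we have ${\rm Re}\,\rho(u+it)\ge\rho(u)\cos\pi t$. It follows that ${\rm Im}\,z(u+i/4)\ge cN\rho(u)-C$. Also $|\rho'(u+i/4)|\le C\rho(u)$.

Shift the contour by $\pm i/4$ in each Fourier term of Eq. (13). Using $N\rho\ge2Y$ and $dY=-N\rho\,du$, we obtain
$$
|X|\le C\int_0^UN\rho\,e^{-cN\rho}du\le Ce^{-cN/4\xi}\int_0^\infty e^{-cY}dY .\qquad∎
$$

### 5.2 The Gaussian line

The limiting values in the next theorem are classical [4,20,22]. We include it because it follows from the same sum rule.

**Theorem 2.** *Fix $0<\lambda<1$ and $0<\kappa<1$ with $\kappa\le2\gamma/(\pi-\gamma)$. With constants depending also on $\lambda$ and $\kappa$,*
$$
x_{S,0}(N)=S^2x_p+O(N^{-2\kappa}+N^{-1}),\qquad x_{0,1}(N)=\frac1{4x_p}+O(N^{-\kappa}).
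$$

*Proof.* Insert Eqs. (8) and (9) into Eq. (16). By antisymmetry, as $A\to\infty$,
$$
\int_0^Adu\int_0^\infty dv\,f(u)f(v)R'(u-v)=\int_0^Adu\int_A^\infty dv\,f(u)f(v)R'(u-v)\to f(\infty)^2\int_0^\infty R .
$$
Since $1-\int_JR=1/4x_p$, this gives
$$
X=\frac{f(\infty)^2}{4x_p}-\frac1{12}-2\int_0^\infty f\sigma'+2\int_0^\infty\!\!\int_0^\infty f(u)f(v)R'(u+v)\,du\,dv+O(1/N).
$$
Here $f(\infty)=2x_pS$ for $\epsilon=0$, and $f(\infty)=1$ for $\epsilon=1$.

The functions $\sigma'$ and $R$, and their derivatives, are $O(e^{-\pi\kappa|u|})$. By Lemma 2, each integration against $f$ contributes a factor
$$
C\int_0^\infty\min\left(1,e^{-\pi(\Lambda-u)}\right)e^{-\pi\kappa u}\,du\le CN^{-\kappa}.
$$
The single integral is absent when $\epsilon=0$. ∎

### 5.3 The Kosterlitz–Thouless flow

For $N<\xi$ define
$$
\delta=|\gamma|+\frac1{\ln N}+\frac1{\ln(\xi/N)},\qquad l=\ln N+\tfrac12\ln\frac1\delta,\tag{19}
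$$
and let $g_\parallel,g_\perp$ be given by Eq. (18) with this $l$. For small $\delta$, the sum $|g_\parallel|+g_\perp$ is comparable to $\delta$.

**Theorem 3.** *There are $\delta_0>0$ and $C$, depending only on $S$, such that for all $\lambda$ and $N<\xi$ with $\delta\le\delta_0$,*
$$
\Big|x_{S,0}(N)-S^2\Big(\frac12-\frac{g_\parallel}4\Big)\Big|\le C\delta^2,\qquad
\Big|x_{0,1}(N)-\Big(\frac12+\frac{g_\parallel}4-\frac{g_\perp}2\Big)\Big|\le C\delta^2 .
$$

Up to $O(\delta^2)$, the two couplings can thus be read from the spectrum as $2-4x_{1,0}$ and $2(1-x_{1,0}-x_{0,1})$. If $\lambda\ge1$, or if $\gamma\ln N$ is bounded, then $g_\perp$ is comparable to $\delta$. In that case $l+\frac12\ln g_\perp=\ln N+O(1)$, which is the integrated form of Eq. (17). Dropping the second term of $l$ would change the couplings by order $\delta^2\ln(1/\delta)$, so the theorem resolves the two-loop term.

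*Proof.* Put $d=U-\Lambda$ and $L=\ln(1/\delta)$. By Eq. (11), $|\gamma|+1/\Lambda+1/d$ is comparable to $\delta$. Write $\langle x\rangle=1+{\rm dist}(x,2U\mathbb Z)$, which on the line means $1+|x|$. Eqs. (3), (7) and (8) give, uniformly for small $|\gamma|$,
$$
|a^{(k)}(x)|\le C\langle x\rangle^{-2-k}\quad(k\le3),\qquad R(x)+|R'(x)|\le C\langle x\rangle^{-2},
$$
$$
\int_JR=\tfrac12+O(|\gamma|),\qquad 0\le\sigma(u)\le C\Big(|\gamma|+\frac1{1+U-u}\Big)\quad(0\le u<U).
$$
For $1\le t\le U$,
$$
\int_t^UK_{\alpha,\alpha}=\frac1\pi\arctan\Big(\tan\frac\alpha2\coth\alpha t\Big)+O(|\gamma|)=\frac1{2\pi t}+O(|\gamma|+t^{-3}).
$$
Convolution with $\rho_0$, which has mass $\frac12$ and exponential tails, yields
$$
\int_t^UR=\frac1{4\pi(1+t)}+O\big(|\gamma|+(1+t)^{-2}\big),\qquad0\le t\le U.\tag{20}
$$

*Step 1: outside the sea.* For $\Lambda<u<U$ let $\tau(u)=\min(u-\Lambda,U-u)$. We claim that
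$$
|f(u)-S|\le C\Big(|\gamma|+\frac1{1+\tau(u)}\Big).\tag{21}
$$
Let $B(t)$ be the supremum of $|f-S|$ over the points with $\tau\ge t$. In Eq. (10) we have $Y\le Ce^{-\pi(u-\Lambda)}$. The part of $R*f$ coming from $|v-u|>\tau(u)/4$ is $O(1/(1+\tau(u)))$. In the remaining part, $\tau(v)\ge3\tau(u)/4$. Hence
$$
B(t)\le\tfrac12B(3t/4)+C\Big(|\gamma|+\frac1{1+t}\Big).
$$
Since $B$ is bounded and $\frac12\cdot\frac43<1$, iteration proves Eq. (21).

*Step 2: inside the sea.* For $u=\Lambda-t\in[0,\Lambda]$ we claim that
$$
h(u)=\frac S{4\pi(1+t)}+O\big(\delta+(1+t)^{-3/2}\big).\tag{22}
$$
Use Eqs. (8) and (9), and note that $\sigma(u)=O(\delta)$. By Lemma 2, the range $v<\Lambda$ contributes $O((1+t)^{-2}+\delta^2)$. For $v>\Lambda$, the kernel $R(u+v)$ has integral $O(1/\Lambda+1/d)$.

There remains $\int_\Lambda^UR(v-u)f(v)\,dv$. If $f$ is replaced by $S$, Eq. (20) gives the main term of Eq. (22), since $\int_{U-u}^UR=O(1/d)$. By Eq. (21), the error of this replacement is at most a constant times
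$$
|\gamma|+\int_0^\infty\frac{dt'}{(1+t+t')^2(1+t')}+\int_\Lambda^U\frac{dv}{(1+v-u)^2(1+U-v)},
$$
where the last integral is absent on the line. The first integral is $O((1+t)^{-3/2})$. Splitting the second at $v=\Lambda+d/2$ shows that it is $O(1/d)$. This proves Eq. (22).

*Step 3: linear terms.* On $(0,U)$ let $\omega=w-\frac S2{\bf 1}_{u>\Lambda}$. Thus $\omega=f-h$ below $\Lambda$, and $\omega=-Y$ above it. For smooth $\psi$,
$$
\int\psi\,dw=\frac S2\psi(\Lambda)-\int_0^U\omega\psi'\,du.\tag{23}
$$
Lemma 2 and Eq. (22) give
$$
\Big|\int_0^U\omega\psi\Big|\le C\int_0^U(|\psi|+|\psi'|)\,m\,du,\qquad 
m(u)=e^{-\pi|u-\Lambda|}+\Big(\delta+\frac1{1+\Lambda-u}\Big){\bf 1}_{u<\Lambda}.\tag{24}
$$

Now take $\psi=a(\cdot+\Lambda)$ or $\psi=s'$. In both cases
$$
\int_0^\Lambda|\psi|\le C\delta,\qquad|\psi^{(k)}(u)|\le C\delta^{2+k}\big(1+(u-\Lambda)_+\big)^3\quad(k=0,1).
$$
The contributions of $f$, of $Y$, and of the error in Eq. (22) to $\int\omega\psi$ are therefore $O(\delta^2)$. It follows that
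$$
-\int_0^U\omega\psi=\frac S{4\pi}\int_0^\Lambda\frac{\psi(\Lambda-t)}{1+t}\,dt+O(\delta^2)=\frac{SL}{4\pi}\,\psi(\Lambda)+O(\delta^2).\tag{25}
$$
For the last equality, split the integral at $t_0=\min(\Lambda,1/\delta)$, which is comparable to $1/\delta$. Below $t_0$ use $|\psi(\Lambda-t)-\psi(\Lambda)|\le C\delta^3t$. Above $t_0$ use $\int_0^\Lambda|\psi|\le C\delta$.

*Step 4: the quadratic term.* Applying Eq. (23) twice,
$$
\iint\theta(u+v)\,dw\,dw=\frac{S^2}4\theta(2\Lambda)-S\int_0^U\omega(u)\,a(u+\Lambda)\,du+\iint\omega(u)\omega(v)\,a'(u+v)\,du\,dv .
$$
Let $G(u)=(1+u)^{-3/2}+(1+U-u)^{-3/2}$, so that $\langle u+v\rangle^{-3}\le G(u)G(v)$. Applying Eq. (24) in each variable bounds the last integral by $C(\int Gm)^2$. This is $O(\delta^2)$, because
$$
\int_0^UGm\le C\left(\delta+\Lambda^{-3/2}\ln\Lambda+d^{-3/2}\ln d\right)\le C\delta .
$$

*Step 5: the running couplings.* Since $1/N+N/\xi=O(\delta^2)$, Eqs. (15), (23) and (25) give
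$$
X=\frac{S^2}4-\frac1{12}+\frac{S^2}2\Big[\theta(2\Lambda)+\frac L\pi a(2\Lambda)\Big]+\epsilon\Big[s(\Lambda)+\frac L{2\pi}s'(\Lambda)\Big]+O(\delta^2).
$$
By Eq. (11), $\Lambda+L/2\pi=l/\pi+O(1)$. Within distance $O(L)$ of the arguments above, $a$ and $s'$ are $O(\delta^2)$ and their derivatives are $O(\delta^3)$. Taylor's formula then shows that the two brackets equal $\theta(2l/\pi)$ and $s(l/\pi)$, up to $O(\delta^2)$. Finally, Eq. (4) gives
$$
\theta(2l/\pi)=\tfrac12-\tfrac12g_\parallel+O(\delta^3),\qquad s(l/\pi)=\tfrac12(g_\parallel-g_\perp)+O(\delta^3).
$$
Hence
$$
X=-\tfrac1{12}+S^2\left(\tfrac12-\tfrac14g_\parallel\right)+\tfrac\epsilon2(g_\parallel-g_\perp)+O(\delta^2).
$$
Subtracting the case $S=\epsilon=0$ completes the proof. ∎

### 5.4 The crossover

Theorems 1 and 3 leave out the region where $N$ is comparable to $\xi$.

**Theorem 4.** *Let $N\to\infty$ and $\lambda\downarrow1$ with $N/\xi\to r\in(0,\infty)$. Then $x_{S,0}(N)$ and $x_{0,1}(N)$ converge to limits $\Phi_{S,0}(r)$ and $\Phi_{0,1}(r)$ that depend only on $r$. As $r\to0$, with $1/g=\ln\frac1r-\frac12\ln\ln\frac1r$,*
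$$
\Phi_{S,0}(r)=S^2\Big(\frac12+\frac g4\Big)+O(g^2),\qquad\Phi_{0,1}(r)=\frac12-\frac{3g}4+O(g^2).
$$
*For large $r$, $|\Phi_{0,1}(r)|\le Ce^{-cr}$.*

*Proof.* Constants in this proof may depend on $r$. We measure rapidities from $U$. For $t>0$ put
$$
t_j=U-u_{M+1-j},\qquad\zeta(t)=M/2-z(U-t),\qquad\nu(t)=\#\{j:t_j<t\},
$$
and extend $\zeta$ and $\nu$ as odd functions. Then $F=\zeta-\nu$ is the periodic extension of $f$ evaluated at $U+t$, and $\zeta(t_j)=j-\frac12$. Lemma 1 and Eq. (11) give
$$
t_1\le C,\qquad\zeta\le\tfrac12\ \text{ on }(0,t_1),\qquad\zeta'(t)\ge ce^{\pi t}\ \text{ for }t_1\le t<U .
$$

The functions $h,h',h''$ are bounded. Along a subsequence, therefore, $\zeta$ converges locally in $C^1$ on $t>0$, every $t_j$ converges, and $F$ converges boundedly almost everywhere. The limit retains the three properties above. By Eq. (8) it solves, for $t>0$,
$$
\zeta(t)=\frac{2r}\pi\sinh\pi t-\frac S2-(S-\epsilon)\Big(\frac12-2\int_0^tR_0\Big)+(R_0*F)(t),
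$$
where $R_0$ is the kernel $R$ at $\lambda=1$. Lemma 2 passes to the limit and gives $(R_0*F)(t)=O((1+|t|)^{-2})$.

We show that the limit is unique. Let a second limit be marked by tildes, and let $\Delta$ denote differences. Then
$$
\Delta\zeta=R_0*(\Delta\zeta-\Delta\nu)=O\big((1+|t|)^{-2}\big).
$$
Since $t_j=\frac1\pi\ln j+O(1)$, we get $|t_j-\tilde t_j|\le C/(j\ln^2j)$ for large $j$. Thus $\Delta\nu$ is integrable as well as bounded. Fourier transformation now gives $\widehat{\Delta\zeta}=-e^{-|k|}\widehat{\Delta\nu}$, so that
$$
\int\Delta\zeta\,\Delta\nu\,dt=-\frac1{2\pi}\int e^{-|k|}\,|\widehat{\Delta\nu}|^2\,dk .
$$
On the other hand, suppose that $\Delta\nu(t)>0$ at some $t>0$. Then $t_j<t\le\tilde t_j$ for some $j$, whence $\zeta(t)>j-\frac12\ge\tilde\zeta(t)$. By symmetry, $\Delta\zeta\,\Delta\nu\ge0$ everywhere. It follows that $\Delta\nu=0$ and $\Delta\zeta=0$.

To pass to the energy, let $\chi=-\rho'/\pi\rho$, which vanishes at $\pm U$ and has bounded derivatives. Eqs. (13) and (14) give
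$$
X=-\frac12\int_J\chi'\Big(f^2-\frac1{12}\Big)-\int_J\chi fh'+\frac{2N}\pi(S-\epsilon)\rho(U).
$$
By Lemma 2, the range $|u|<U-A$ contributes $O(e^{-\pi A})$ for large $A$. The rest converges by dominated convergence, since $\chi(U-t)\to\tanh\pi t$ and $N\rho(U)\to2r$. Hence $X$ converges to a limit determined by $r$.

In this limit $\delta\to1/\ln(1/r)$, $g_\perp\to g$ and $g_\parallel\to-g$ for small $r$. The asymptotic statements now follow from Theorems 3 and 1. ∎

Table 1 compares the results with the simulations of Ref. [1].

| $\lambda$ | Monte Carlo RG estimate [1] | $y_{0,1}(N)$ |
|---|---|---|
| $7$ | $1.9811$ | $2+O(e^{-cN})$ |
| $\frac12$ | $1.305$ | $\frac54+O(N^{-\kappa})$ for every $\kappa<1$ |
| $1$ | $1.563$ | $\frac32+\frac1{4\ln N}-\frac{\ln\ln N}{8\ln^2N}+O(\ln^{-2}N)$ |

*Table 1. The middle column lists the entries $n=4$, $m=1$ of Ref. [1]. The last column follows from Theorems 1–3. The two columns use different finite-size estimators, so only their limits are expected to agree. The remaining point of Ref. [1], $\lambda=0$, is the free-fermion case.*

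## 6 Discussion and Conclusions

We have proved that the finite-size exponents of the XXZ chain obey the two-loop KT equations uniformly through the transition. The theorems cover the exponent estimated by Novotny and Evertz, and also those of $O_{1,0}$ and $O_{2,0}$. On the ordered side, $y_{0,1}$ crosses from $\frac32$ to $2$ along a single scaling function. The crossover occurs at $\ln N=\pi^2/2\eta+O(1)$, and $\pi^2/2\eta\sim\pi^2/\sqrt{8(\lambda-1)}$ is the essential singularity of Kosterlitz.

The proof also shows where the flow comes from. The coupling $g_\parallel$ is set by the scattering phase between the two edges of the sea. The two-loop term arises because the tail in Eq. (22) displaces each edge by $L/2\pi$.

Several questions remain. Our exponents are defined through energy gaps, and we prove nothing about correlation functions or about the Monte Carlo estimator itself. We have not shown that $E_{0,1}$ remains the lowest level of its symmetry sector away from $\lambda=1$. Nor have we determined the coefficient of the $O(\delta^2)$ terms, for which Ref. [6] makes a prediction in the case of $x_{S,0}$.
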